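\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hw}{\operatorname{hw}}
\newcommand{\Fr}{\mathscr{P}}
\newcommand{\Lang}{\mathscr{L}}
\newcommand{\Bs}{\mathbf{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Ceff}{\mathcal{C}_0}
\newcommand{\Cmin}{\mathcal{C}_{\min}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
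\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title[Minimal weights of Siegel modular forms]
{The minimal weights of Siegel modular forms (mod $p$) span an explicit cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $g\geq 2$ and $N\geq 3$, and let $p\nmid N$ be a prime.  We
  construct finitely many Hasse invariants such that every nonzero
  vector-valued Siegel modular form (mod $p$) of dimension $g$ and
  level $N$ is a monomial in them times a form whose weight lies in an
  explicit polyhedral cone, and we show that this cone is optimal.  For
  each weight we also find, up to passing to a multiple, the exact power
  of each invariant that divides all forms of that weight.  This is the
  Siegel analogue of the theorem of Diamond and Kassaei on Hilbert
  modular forms; partial results were known for $g\leq 3$.  The proof
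  combines restriction to a Hecke-stable family of modular curves with
  the invariant theory of the Hasse--Witt matrix.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the divisibility of modular forms (mod $p$)
by Hasse invariants.  Answering a question of Andreatta and
Goren~\cite[15.8]{AG}, Diamond and Kassaei~\cite{DK1,DK2} showed that a
Hilbert modular form divisible by no partial Hasse invariant has its
weight in a certain \emph{minimal cone}.  This cone underlies the
geometric Serre weight conjecture of~\cite{DS}.  The problem of defining
and computing minimal cones for other Shimura varieties is raised in the
introduction to~\cite{DK3}.  Goldring and Koskivirta~\cite{GK} have
proved divisibility theorems for several groups of semisimple rank at
most $3$.  In the Siegel case these concern one partial Hasse invariant,
for $g=2$, and for $g=3$ when $p\geq 5$.

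Our main result, Theorem~\ref{thm:main}, solves the problem for Siegel
modular forms, for every $g$ and every $p$.  We list the divisors along
which a weight and all its multiples can force a form to vanish, we
compute the orders of vanishing, and we give inequalities defining the
minimal cone.  All of these are read off from the divided differences of
certain products of linear forms $px_i-x_j$.  Two features distinguish
the answer from the Hilbert case when $g\geq 3$: the partial Hasse
invariants no longer suffice, and the minimal cone contains weights with
negative entries.  Our optimality statements allow the weight to be
replaced by a multiple, and we do not treat other Shimura varieties.

The closest earlier work in arbitrary dimension is due to Koskivirta,
who proved in~\cite{K3} that the weights of nonzero Siegel forms span
the same cone as the weights of sections on the stack of $G$-zips.  We
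use two of his ideas: restriction to Shimura subvarieties followed by an
appeal to Chai's density theorem~\cite{K2}, and the description of
sections on the stack of $G$-zips as invariants of a finite
group~\cite{K1}.  We need a version of his comparison that holds point
by point, so we give full proofs of these steps.  The invariant theory
is modelled on the Hermitian eigenvalue problem, where inequalities come
from the Hilbert--Mumford criterion~\cite{BS} and rigid divisors come
from Schubert conditions of codimension one~\cite{Be}.

We begin in \S\ref{sect:two} with $g=2$.  The result there is not new,
but it displays the geometric idea in terms of binary forms.  In
\S\ref{sect:flag} we set up the flag space and collect the facts about
the moduli space that we use.  The main result is stated in
\S\ref{sect:cone}, with examples.  In \S\ref{sect:semi} we study
semi-invariants of matrices, and in \S\ref{sect:proof} we prove the main
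result; along the way we determine the stable base locus of every weight
over the ordinary locus.  Lastly, \S\ref{sect:comparison} compares the
outcome with~\cite{GK} and with the question of Andreatta and Goren.

\section{Abelian surfaces: $g=2$}\label{sect:two}
Throughout, $p$ is a prime, $\F$ is an algebraic closure of $\F_p$, and
$N\geq 3$ is prime to $p$.  Let $\E$ be the Hodge bundle on the moduli
space of principally polarized abelian surfaces over $\F$ with level $N$
structure.  A form of weight $(k_1,k_2)$ is a section of
$\Sym^{k_1-k_2}\E\otimes(\det\E)^{k_2}$.

An ordinary surface has a basis $\epsilon_1,\epsilon_2$ of invariant
differentials fixed by the Cartier operator.  It is unique up to
$\GL_2(\F_p)$, so
\begin{equation*}
  H=\frac{\epsilon_1\epsilon_2^p-\epsilon_1^p\epsilon_2}
  {\epsilon_1\wedge\epsilon_2}
\end{equation*}
does not depend on the basis.  This expression extends to a form of
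weight $(p,-1)$: in the language of \S\ref{sect:flag}, it is the upper
right entry of the Hasse--Witt matrix.

\begin{thm}[compare~\cite{GK}]\label{thm:two}
  If $k_2<0$, then every form $f$ of weight $(k_1,k_2)$ is divisible by
  $H^{-k_2}$.
\end{thm}
\begin{proof}
  At an ordinary point, write
  \begin{equation*}
    f=\sum_i c_i\,\epsilon_1^i\epsilon_2^{k_1-k_2-i}\,
    (\epsilon_1\wedge\epsilon_2)^{k_2}.
  \end{equation*}
  Suppose that the point is in the prime-to-$p$ Hecke orbit of a product
  $E\times E'$, and that $\epsilon_1$ and $\epsilon_2$ come from the two
  factors.  Letting $E$ vary exhibits $c_i$ as a value of an elliptic
  modular form of weight $i+k_2$, so $c_i=0$ for $i<-k_2$.  By density
  the same holds for all ordinary points and all Cartier-fixed bases;
  the details are given, for any $g$, in Proposition~\ref{prop:values}.

  The binary form $f$ is therefore divisible by the $(-k_2)$-th power of
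  every nonzero $\F_p$-linear combination of $\epsilon_1$ and
  $\epsilon_2$.  Up to scalars there are $p+1$ of these, and their
  product is the numerator of $H$.  So $fH^{k_2}$ is regular over the
  ordinary locus.  It is regular everywhere because $H$ does not vanish
  along any component of the complement (Lemma~\ref{lem:transfer}).
\end{proof}

\section{The flag space and the Hasse--Witt matrix}\label{sect:flag}
From now on $g\geq 2$ is arbitrary.  Fix a primitive $N$-th root of
unity in $\F$, and let $X$ be the moduli space over $\F$ of principally
polarized abelian varieties of dimension $g$ with symplectic level $N$
structure.  It is smooth and irreducible.  Let $\E$ be its Hodge bundle.

Put $G=\GL_g$ and $\Gamma=\GL_g(\F_p)$.  Let $B\subset G$ be the group of
\emph{lower} triangular matrices and $T$ the diagonal torus.  We identify
a weight $\lambda=(k_1,\dots,k_g)\in\Z^g$ with the linear form
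$\sum k_ix_i$, and we write
\begin{equation*}
  b^\lambda=\prod b_{ii}^{k_i}\quad(b\in B),\qquad
  \pair{\lambda}{u}=\sum k_iu_i\quad(u\in\Q^g).
\end{equation*}
A vector $\lambda\in\Q^g$ is \emph{dominant} if $k_1\geq\dots\geq k_g$.

Let $\Fr$ be the variety of pairs $(x,e)$ with $x\in X$ and
$e=(e_1,\dots,e_g)$ a basis of $\E_x$.  It is a right $G$-torsor over
$X$, and $Y=\Fr/B$ is the \emph{flag space}.  The space of Siegel modular
forms (mod $p$) of weight $\lambda$ is
\begin{equation*}
  M_\lambda=\{f\in\mathscr{O}(\Fr):f(x,eb)=b^{-\lambda}f(x,e)
  \text{ for all }b\in B\}.
\end{equation*}
Forms are thus sections of line bundles on the smooth variety $Y$, and
divisors and divisibility are understood in this sense.  To recover the
vector-valued description, put
\begin{equation*}
  V_\lambda=\{v\in\mathscr{O}(G):v(ab)=b^{-\lambda}v(a)
  \text{ for all }b\in B\},\qquad (\gamma v)(a)=v(\gamma^{-1}a).
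\end{equation*}
This finite-dimensional representation of $G$ is nonzero exactly when
$\lambda$ is dominant.  A form $f$ has values $f_{x,e}\in V_\lambda$,
given by $f_{x,e}(a)=f(x,ea)$, and these satisfy
$f_{x,e\gamma}=\gamma^{-1}f_{x,e}$.  In this way $M_\lambda$ is the space
of sections of the vector bundle $\E_\lambda$ on $X$ attached to
$V_\lambda$.

Verschiebung induces a linear map $\E\to\E^{(p)}$.  Its matrix in the
bases $e$ and $e^{(p)}$ is the \emph{Hasse--Witt matrix} $\hw(x,e)$.  Let
$G$ act on the space $\Mat$ of $g\times g$ matrices by
\begin{equation*}
  a\cdot m=a^{(p)}ma^{-1},
\end{equation*}
where $a^{(p)}$ is obtained by raising the entries of $a$ to the $p$-th
power.  Then $\hw(x,ea)=a^{-1}\cdot\hw(x,e)$.  The matrix $\hw(x,e)$ is
invertible exactly when $x$ is ordinary; we write $X^\circ$, $\Fr^\circ$
and $Y^\circ$ for the ordinary loci.  The Lang map
\begin{equation*}
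  \Lang:G\longrightarrow G,\qquad \Lang(a)=a^{-1}\cdot 1=(a^{(p)})^{-1}a,
\end{equation*}
is finite \'etale and identifies $\Gamma\backslash G$ with $G$.  Hence the
\emph{Igusa variety} $I=\hw^{-1}(1)$ is a $\Gamma$-torsor over $X^\circ$.

Here is what we need to know about $X$.
\begin{fact}\label{fact}\hfill
  \begin{enumerate}
  \item {\upshape(Koecher principle, \cite[\S 2]{La})} Let $\bar X$ be a
    smooth toroidal compactification of $X$, and extend $\E$ by the
    invariant differentials of the semi-abelian scheme over $\bar X$.
    Then every section of $\E_\lambda$ extends to $\bar X$.  In
    particular $M_0=\F$.
  \item {\upshape(\cite[\S V.2]{FC})} For each $x\in X$ there is a form of
    some weight $(l,\dots,l)$, $l>0$, which does not vanish at $x$.
  \item {\upshape(\cite[\S V.7]{FC})} The variety $I$ is irreducible.
  \item {\upshape(\cite{NO})} The locus of $p$-rank at most $g-c$ has pure
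    codimension $c$ in $X$.
  \item {\upshape(\cite{Ch})} Let $(A_0,\mu_0)$ be an ordinary principally
    polarized abelian variety of dimension $g$ over $\F$.  The points of
    $X$ whose underlying $(A,\mu)$ admits an isogeny $\phi:A_0\to A$ with
    $\phi^*\mu=d\mu_0$, $p\nmid d$, are dense in $X$.
  \end{enumerate}
\end{fact}

A polynomial $F$ on $\Mat$ is a \emph{semi-invariant} of weight $\lambda$
if $F(b\cdot m)=b^\lambda F(m)$ for all $b\in B$.  In that case
$F\circ\hw\in M_\lambda$, and we call it a \emph{Hasse--Witt form}.  For
instance, $\det$ has weight $(p-1,\dots,p-1)$ and gives the classical
Hasse invariant.  We put $\delta(z)=\diag(z,1,\dots,1)$.

\begin{lem}\label{lem:transfer}\hfill
  \begin{enumerate}
  \item The map $\hw:\Fr^\circ\to G$ is smooth and surjective with
    irreducible fibres.
  \item If a polynomial $F$ is not divisible by $\det$, then $F$ is not
    identically zero on the orbit $G\cdot\delta(0)$, and $F\circ\hw$ is
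    not identically zero on any component of $\Fr-\Fr^\circ$.
  \item If $F$ is an irreducible semi-invariant not divisible by $\det$,
    then the divisor of $F\circ\hw$ on $Y$ is prime and meets $Y^\circ$.
  \end{enumerate}
\end{lem}
\begin{proof}
  (a) The equation $\hw(x,e)=\Lang(a)$ says that $(x,ea^{-1})\in I$.  So
  the base change of $\hw$ along $\Lang$ is the projection
  $I\times G\to G$, and we apply Fact~\ref{fact}(c).

  (b) Regard a matrix as a semilinear operator.  If its bijective part
  has dimension $g-1$, then that part has a basis of fixed vectors and
  the operator vanishes on the complementary nilpotent part.  So these
  matrices form the single orbit $G\cdot\delta(0)$.  They also form a
  nonempty open subset of the irreducible hypersurface $\det=0$, which
  gives the first claim.  By Fact~\ref{fact}(d), each component of
  $X-X^\circ$ contains a point $x$ of $p$-rank $g-1$, and as $e$ varies
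  $\hw(x,e)$ runs through $G\cdot\delta(0)$.

  (c) By (a) the divisor is reduced and irreducible over $X^\circ$, and by
  (b) it has no other components.
\end{proof}

\section{The minimal cone}\label{sect:cone}
Let $\TT$ be the set of nondecreasing vectors $t=(t_1,\dots,t_g)$ whose
set of nonzero entries is $\{1,p,\dots,p^c\}$ for some $c\geq 0$.  It has
$2^g-1$ elements.  For $t\in\TT$ put
\begin{equation*}
  P_t=\prod_{(i,j):\ pt_i<t_j}(px_i-x_j)\in\Z[x_1,\dots,x_g].
\end{equation*}
The symmetric group permutes the variables, and it acts on vectors by
$(wt)_{w(i)}=t_i$.  Let $s_i$ be the transposition $(i,i+1)$ and let
\begin{equation*}
  \partial_iP=\frac{P-s_iP}{x_i-x_{i+1}}.
\end{equation*}
Recall that $\partial_{i_1}\cdots\partial_{i_l}$ is zero unless the word
$w=s_{i_1}\cdots s_{i_l}$ is reduced, in which case it depends only on
$w$ and is denoted $\partial_w$.

We call $(t,w)$ a \emph{test pair of degree $c$} if $t\in\TT$ and the
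homogeneous polynomial $\partial_wP_t$ is nonzero of degree $c$.  Define
two rational polyhedral cones by
\begin{align*}
  \Ceff&=\{\lambda\in\Q^g\text{ dominant}:\pair{\lambda}{wt}\geq 0
  \text{ for all test pairs of degree }0\},\\
  \Cmin&=\{\lambda\in\Ceff:\pair{\lambda}{wt}\geq 0
  \text{ for all test pairs of degree }1\}.
\end{align*}
For a test pair of degree $1$, the linear form $\partial_wP_t$ is itself
a weight.  We call the pair \emph{rigid} if
$\pair{\partial_wP_t}{wt}<0$.  Two rigid pairs are \emph{equivalent} if
their linear forms are positive multiples of each other.  Let
$\RR_1,\dots,\RR_r$ be the equivalence classes.

The \emph{fixed divisor} of a nonzero space $M_\lambda$ is the largest
effective divisor on $Y$ contained in the divisors of all its nonzero
elements.  Our main result is the following.

\begin{thm}\label{thm:main}
  Let $g\geq 2$ and $N\geq 3$, and let $p\nmid N$ be any prime.  There are
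  Hasse--Witt forms $H_1,\dots,H_r$, with distinct prime divisors
  $D_1,\dots,D_r$, such that the weight $\eta_j$ of $H_j$ is a positive
  multiple of $\partial_wP_t$ for $(t,w)\in\RR_j$, and such that the
  following statements hold with
  \begin{equation}\label{eq:sigma}
    \sigma_j(\lambda)=\max\left(\{0\}\cup
      \left\{\frac{\pair{\lambda}{wt}}{\pair{\eta_j}{wt}}:
      (t,w)\in\RR_j\right\}\right).
  \end{equation}
  \begin{enumerate}
  \item Every nonzero $f\in M_\lambda$ can be written uniquely as
    $f=f_0H_1^{n_1}\cdots H_r^{n_r}$ with $f_0$ divisible by no $H_j$.
    The weight of $f_0$ lies in $\Cmin$.  Moreover $\lambda\in\Ceff$ and
    $n_j\geq\sigma_j(\lambda)$ for all $j$.
  \item If $\lambda\in\Ceff$ and $n$ is sufficiently divisible, then
    $M_{n\lambda}$ is nonzero and its fixed divisor is exactly
    $n\sum_j\sigma_j(\lambda)D_j$.
  \item The fixed divisor in {\upshape(b)} is zero if and only if
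    $\lambda\in\Cmin$.
  \item For all $j$ and all $n\geq 0$, the space $M_{n\eta_j}$ is spanned
    by $H_j^n$.
  \end{enumerate}
\end{thm}

\begin{rem}
  By (c), the cone in (a) cannot be made smaller, even if finitely many
  further forms are added to the list.  By (c) and (d), no $H_j$ can be
  left out.  Also, an isogeny of degree prime to $p$ identifies the
  invariant differentials and commutes with Verschiebung.  So
  multiplication by $H_j$ commutes with the prime-to-$Np$ Hecke
  correspondences on $X$, acting by unnormalized sums over isogenies.  If
  $f$ is an eigenform, then $f_0$ is one with the same eigenvalues.
\end{rem}

We shall see that $\partial_wP_t$ is an \emph{integer} multiple of
$\eta_j$, which determines $\eta_j$ in the examples below.

\begin{ex}
  Let $g=2$.  The only nonconstant $P_t$ is $P_{(0,1)}=px_1-x_2$.  So
  $r=1$, $\eta_1=(p,-1)$ and $\sigma_1(\lambda)=\max(0,-k_2)$, as in
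  Theorem~\ref{thm:two}.  The minimal cone is $k_1\geq k_2\geq 0$.
\end{ex}

\begin{ex}\label{ex:three}
  Let $g=3$.  There are four test pairs of degree $1$:
  \begin{equation*}
    \begin{array}{c|c|c|c|c}
      t & w & \partial_wP_t & wt & \pair{\partial_wP_t}{wt}\\ \hline
      (1,p,p^2) & 1 & (p,0,-1) & (1,p,p^2) & p-p^2\\
      (0,1,p) & s_1 & (p^2,p^2,-p-1) & (1,0,p) & -p\\
      (0,0,1) & s_2 & (p^2+p,-1,-1) & (0,1,0) & -1\\
      (0,1,1) & s_1 & (p^2,p^2,-p-1) & (1,0,1) & p^2-p-1
    \end{array}
  \end{equation*}
  The first three are rigid, so $r=3$.  A form of weight $(k_1,k_2,k_3)$
  vanishes along $D_1$, $D_2$, $D_3$ to orders at least
  \begin{equation*}
    -\frac{k_1+pk_2+p^2k_3}{p^2-p},\qquad -\frac{k_1+pk_3}{p},\qquad -k_2,
  \end{equation*}
  and $\Cmin$ consists of the dominant weights for which none of these
  numbers is positive.
\end{ex}

\begin{ex}
  Let $g=4$, $t=(1,p,p^2,p^3)$ and $w=s_3s_2$.  Then
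  \begin{equation*}
    \partial_2P_t=(px_1-x_4)(p^2x_1-x_4),\qquad
    \partial_wP_t=(p^2+p)x_1-x_3-x_4,
  \end{equation*}
  and $wt=(1,p^2,p^3,p)$.  This pair is rigid.  Hence a certain form of
  weight $(p^2+p,0,-1,-1)$ divides every form with
  $k_1+p^2k_2+p^3k_3+pk_4<0$.
\end{ex}

The proof has two halves.  We first find the invertible matrices at which
all semi-invariants of weight a multiple of $\lambda$ vanish.  We then
show that, at ordinary points, all modular forms of these weights vanish
wherever the Hasse--Witt forms do.

\section{Semi-invariants}\label{sect:semi}
For $u\in\Z^g$ let $z^u=\diag(z^{u_1},\dots,z^{u_g})$.  Its action on
$\Mat$ multiplies the entry $m_{ij}$ by $z^{pu_i-u_j}$.  So
$\lim_{z\to 0}z^u\cdot m$ exists exactly when $m$ lies in
\begin{equation*}
  \Mat_u=\{m\in\Mat:m_{ij}=0\text{ whenever }pu_i<u_j\}.
\end{equation*}
Let $Z_u$ be the closure of $B\cdot\Mat_u$.  It is irreducible and
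$B$-stable, and it contains the identity matrix if all $u_i\geq 0$.

\begin{prop}\label{prop:HM}
  Let $\lambda\in\Z^g$ be dominant.
  \begin{enumerate}
  \item If $\pair{\lambda}{u}<0$, then all semi-invariants of weight
    $n\lambda$, $n\geq 1$, vanish on $Z_u$.
  \item If they all vanish at an invertible matrix $m$, then
    $m\in Z_{wt}$ for some $t\in\TT$ and some permutation $w$ with
    $\pair{\lambda}{wt}<0$.
  \end{enumerate}
\end{prop}
\begin{proof}
  (a) If $m\in\Mat_u$ and $F$ has weight $n\lambda$, then
  $F(z^u\cdot m)=z^{n\pair{\lambda}{u}}F(m)$ is a polynomial in $z$, so
  $F(m)=0$.  The zero set of $F$ is closed and $B$-stable.

  (b) Let $\xi\in V_\lambda^\vee$ be evaluation at $1$.  It is nonzero,
  and $b\xi=b^{-\lambda}\xi$ for $b\in B$.  We claim that the closure of
  the $G$-orbit of $(m,\xi)$ in $\Mat\times V_\lambda^\vee$ meets
  $\Mat\times\{0\}$.  If not, then since $G$ is reductive there is an
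  invariant polynomial $J$ vanishing on $\Mat\times\{0\}$ but not at
  $(m,\xi)$.  We may take $J$ homogeneous of some degree $n\geq 1$ in the
  second variable.  Then $J(-,\xi)$ is a semi-invariant of weight
  $n\lambda$ which is nonzero at $m$, a contradiction.

  By the Hilbert--Mumford criterion in Kempf's form
  \cite[Theorem 1.4]{Ke}, a closed $G$-stable subset which meets an orbit
  closure can be reached from any point of the orbit along a
  cocharacter.  So there is a cocharacter $\chi$ of $G$ with
  \begin{equation*}
    \lim_{z\to 0}\chi(z)(m,\xi)\in\Mat\times\{0\}.
  \end{equation*}
  This property survives conjugating $\chi$ by an element of the parabolic
  subgroup $\{q:\lim_{z\to0}\chi(z)q\chi(z)^{-1}\text{ exists}\}$.  That
  subgroup has a maximal torus in common with $B$, so we may assume
  $\chi(z)=bz^ub^{-1}$ with $b\in B$ and $u\in\Z^g$.  Then
  $m'=b^{-1}\cdot m$ lies in $\Mat_u$, and $\pair{\lambda}{u}<0$ because
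  $\chi(z)\xi=z^{-\pair{\lambda}{u}}\xi$ tends to $0$.

  It remains to replace $u$ by a permutation of an element of $\TT$.
  Consider the cone
  \begin{equation*}
    K=\{u\in\Q^g:pu_i\geq u_j\text{ whenever }m'_{ij}\neq 0\}.
  \end{equation*}
  Let $u_i$ be the smallest entry of an element of $K$.  The $i$-th row of
  $m'$ is nonzero, so $pu_i\geq u_j\geq u_i$ for some $j$, whence
  $u_i\geq 0$.  Thus $K$ is pointed, and we may choose $u$ on an extremal
  ray of $K$ with $\pair{\lambda}{u}<0$.  Scale $u$ so that its smallest
  nonzero entry is $1$.  Let $c$ be maximal such that $1,p,\dots,p^c$ all
  occur in $u$, and let $u'$ be obtained by keeping the entries with these
  values and replacing the others by $0$.  Whenever $pu_i=u_j$ we also
  have $pu'_i=u'_j$.  Hence $u\pm\varepsilon u'\in K$ for small
  $\varepsilon$, and extremality gives $u=u'$.  So $u=wt$ with $t\in\TT$,
  and $m\in B\cdot\Mat_u$.
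\end{proof}

Next we compute the codimension of $Z_{wt}$.  A $T$-stable irreducible
closed subvariety $Z\subset\Mat$ of codimension $c$ has a class
$[Z]\in\Z[x_1,\dots,x_g]$, of degree $c$, in the equivariant Chow ring of
$\Mat$ (see~\cite{Br}).  We normalize signs as follows: if $\varphi$ is a
nonzero rational function on a $T$-variety $W$ with
$\varphi(\tau y)=\tau^\mu\varphi(y)$ for $\tau\in T$, then the divisor of
$\varphi$ has class $\mu\,[W]$.  In particular $[\Mat_t]=P_t$, and the
class of the zero set of an irreducible semi-invariant is its weight.  A
scalar $z\in T$ acts on $\Mat$ by $z^{p-1}$.  So $Z$ is a cone, and the
value of $[Z]$ at $(1,\dots,1)$ is $(p-1)^c\deg Z$.  Hence $[Z]\neq 0$.

The link between such classes and divided differences goes back to
Joseph~\cite{Jo}; we include the short argument.

\begin{prop}\label{prop:classes}\hfill
  \begin{enumerate}
  \item If $(t,w)$ is a test pair of degree $c$, then $Z_{wt}$ has
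    codimension $c$, and $\partial_wP_t$ is a positive integer multiple of
    $[Z_{wt}]$.
  \item For any $t\in\TT$ and any permutation $w$ there is a test pair
    $(t,v)$ such that $Z_{vt}=Z_{wt}$ and
    $\pair{\lambda}{vt}\leq\pair{\lambda}{wt}$ for all dominant $\lambda$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Let $G_i=B\cup Bs_iB$, and let $Z\subset\Mat$ be closed, irreducible and
  $B$-stable.  The variety
  \begin{equation*}
    \widetilde Z=\{(aB,m)\in G_i/B\times\Mat:a^{-1}\cdot m\in Z\}
  \end{equation*}
  is a locally trivial bundle with fibre $Z$ over
  $G_i/B\cong\mathbb{P}^1$.  Its projection $\pi$ to $\Mat$ is proper,
  with image $G_i\cdot Z$.  The standard coordinate on $G_i/B$ has weight
  $x_i-x_{i+1}$, a zero at $B$ and a pole at $s_iB$.  Pushing forward its
  divisor gives $[Z]-s_i[Z]=(x_i-x_{i+1})\pi_*[\widetilde Z]$, that is,
  $\partial_i[Z]=\pi_*[\widetilde Z]$.  There are therefore two
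  possibilities:
  \begin{itemize}
  \item $G_i\cdot Z=Z$ and $\partial_i[Z]=0$;
  \item $G_i\cdot Z$ has dimension $\dim Z+1$, and $\partial_i[Z]$ is a
    positive integer multiple of $[G_i\cdot Z]$.
  \end{itemize}

  For $b\in B$, the entry $(b\cdot m)_{ij}$ is a linear combination of the
  $m_{i'j'}$ with $i'\leq i$ and $j'\geq j$.  Since $t$ is nondecreasing,
  it follows that $\Mat_t$ is $B$-stable.  Permutation matrices satisfy
  $w\cdot\Mat_t=\Mat_{wt}$.  If $w=s_{i_1}\cdots s_{i_l}$ is reduced, then
  $G_{i_1}\cdots G_{i_l}$ is the closure of $BwB$, and so
  \begin{equation*}
    Z_{wt}=G_{i_1}\cdots G_{i_l}\cdot\Mat_t.
  \end{equation*}
  Apply the factors one at a time, from the right.  If
  $\partial_wP_t\neq 0$, the dimension rises at each step, and (a) follows.

  In general, omit the steps at which the dimension does not rise.  The
  remaining subword yields the same variety, and its divided difference
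  operator does not kill $P_t$.  So it is a reduced word for some $v$
  such that $(t,v)$ is a test pair and $Z_{vt}=Z_{wt}$.  Moreover
  $v\leq w$ in the Bruhat order.  This order is generated by the moves
  $v\mapsto v\circ(i,j)$ with $i<j$ and $v(i)<v(j)$.  Such a move
  increases $\pair{\lambda}{vt}$ by
  $(k_{v(i)}-k_{v(j)})(t_j-t_i)\geq 0$, which proves (b).
\end{proof}

\section{Proof of the main result}\label{sect:proof}
Write $V_\lambda=\bigoplus_{n\in\Z}V_\lambda(n)$, where $\delta(z)$ acts
on $V_\lambda(n)$ by $z^n$, and put
\begin{equation*}
  V_\lambda^+=\Big\{v\in V_\lambda:\gamma v\in
  \bigoplus_{n\geq 0}V_\lambda(n)\text{ for all }\gamma\in\Gamma\Big\}.
\end{equation*}
This subspace is $\Gamma$-stable, and
$V_\lambda^+V_\mu^+\subset V_{\lambda+\mu}^+$.  The next proposition is a
variant of Theorem~2 in the introduction to~\cite{K2}, with modular curves
in place of Hilbert modular varieties.

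\begin{prop}\label{prop:values}
  If $f\in M_\lambda$ and $(x,e)\in I$, then $f_{x,e}\in V_\lambda^+$.
\end{prop}
\begin{proof}
  Let $I'\subset I$ be the closed subset on which
  $f_{x,e}\in\bigoplus_{n\geq 0}V_\lambda(n)$.  Since
  $f_{x,e\gamma}=\gamma^{-1}f_{x,e}$, we must show that $I'=I$.  As $I$ is
  irreducible and finite over $X^\circ$, it suffices to show that $I'$ has
  dense image in $X$.

  Fix an ordinary elliptic curve $E$ and an ordinary principally polarized
  abelian variety $A'$ of dimension $g-1$.  Let $x$ be one of the points
  provided by Fact~\ref{fact}(e) for $A_0=E\times A'$, with its isogeny
  $\phi$ and its integer $d$.  We will find a point of $I'$ over $x$.

  Let $C$ be a connected modular curve over $\F$ of full level $dN$, with
  universal elliptic curve $\mathcal{E}$, and choose a point of $C$ with
  fibre $E$.  The $dN$-torsion of $\mathcal{E}\times A'$ is constant, as is
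  its Weil pairing.  So $\ker\phi$ spreads out to a maximal isotropic
  subgroup of the $d$-torsion.  The quotient
  \begin{equation*}
    \phi:\mathcal{E}\times A'\longrightarrow\mathcal{A}
  \end{equation*}
  is principally polarized and has constant $N$-torsion.  The level
  structure of $x$ therefore extends over $C$, and we get a map $C\to X$
  passing through $x$.

  This map extends to a map $\bar C\to\bar X$ from the smooth
  compactification of $C$.  Both $\phi$ and $d\phi^{-1}$ extend to the
  semi-abelian models over $\bar C$, by \cite[Proposition I.2.7]{FC}.  As
  $p\nmid d$, we obtain an isomorphism
  \begin{equation*}
    \phi^*:\E|_{\bar C}\cong\omega\oplus
    \big(\mathrm{H}^0(A',\Omega^1)\otimes\mathscr{O}_{\bar C}\big),
  \end{equation*}
  where $\omega$ is the Hodge bundle of $\bar C$.  Choose a Cartier-fixed
  basis $\epsilon_2,\dots,\epsilon_g$ of $\mathrm{H}^0(A',\Omega^1)$.  It
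  gives a decomposition
  \begin{equation*}
    \E_\lambda|_{\bar C}\cong\bigoplus_n\omega^{\otimes n}\otimes
    V_\lambda(n).
  \end{equation*}
  By Fact~\ref{fact}(a), $f$ pulls back to a section of this bundle.  Its
  components with $n<0$ vanish, because $\deg\omega>0$.

  Now let $\epsilon_1$ be a nonzero Cartier-fixed differential on $E$, and
  let $e$ be the basis of $\E_x$ with
  $\phi^*e=(\epsilon_1,\dots,\epsilon_g)$.  Since $\phi$ commutes with
  Verschiebung we have $(x,e)\in I$, and we have just shown that
  $(x,e)\in I'$.
\end{proof}

\begin{prop}\label{prop:pointwise}
  Let $f\in M_\lambda$ be nonzero at a point of $\Fr^\circ$.  Then for some
  $n\geq 1$ there is a Hasse--Witt form of weight $n\lambda$ which is
  nonzero at the same point.
\end{prop}
\begin{proof}
  Write the point as $(x,ea)$ with $(x,e)\in I$ and $a\in G$; its
  Hasse--Witt matrix is $\Lang(a)$.  The function $v=f_{x,e}$ lies in
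  $V_\lambda^+$, and $v(a)\neq 0$.  For $1\leq n\leq\#\Gamma$, let $v_n$
  be the $n$-th elementary symmetric function of the family
  $(\gamma v)_{\gamma\in\Gamma}$.  It is a $\Gamma$-invariant element of
  $V_{n\lambda}^+$.  The numbers $(\gamma v)(a)$ are not all zero, so we
  can choose $n$ with $v_n(a)\neq 0$.

  What remains is a case of Theorem~1 in the introduction to~\cite{K1},
  and can be seen directly.  By invariance, $v_n=F\circ\Lang$ for a regular
  function $F$ on $G$.  The identity $b\cdot\Lang(q)=\Lang(qb^{-1})$ gives
  $F(b\cdot m)=b^{n\lambda}F(m)$.  We need $F$ to be a polynomial on
  $\Mat$.  Otherwise $F=F'/\det^c$, with $c>0$ and $F'$ a polynomial not
  divisible by $\det$.  By Lemma~\ref{lem:transfer}(b) there is $q\in G$
  with $F'(q^{-1}\cdot\delta(0))\neq 0$.  Then
  \begin{equation*}
    (\delta(z)v_n)(q)=F\big(\Lang(\delta(z)^{-1}q)\big)
    =F\big(q^{-1}\cdot\delta(z^{p-1})\big)
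  \end{equation*}
  has a pole at $z=0$, which contradicts $v_n\in V_{n\lambda}^+$.
\end{proof}

For $\lambda\in\Q^g$, the \emph{stable base locus} $\Bs(\lambda)\subset Y$
is the set of common zeros of the spaces $M_{n\lambda}$, where $n\geq 1$
and $n\lambda\in\Z^g$.  For $u\in\Z^g$ with all $u_i\geq 0$, let
$Y_u\subset Y^\circ$ be the closed subset where the Hasse--Witt matrix
lies in $Z_u$.  By Lemma~\ref{lem:transfer}(a), it is irreducible and has
the same codimension as $Z_u$.

\begin{thm}\label{thm:base}
  Let $\lambda\in\Q^g$ be dominant.  Then $\Bs(\lambda)$ contains every
  $Y_u$ with $\pair{\lambda}{u}<0$, and
  \begin{equation*}
    \Bs(\lambda)\cap Y^\circ=\bigcup Y_{wt},
  \end{equation*}
  the union being over the test pairs $(t,w)$ with $\pair{\lambda}{wt}<0$.
  The codimension of $Y_{wt}$ is the degree of the test pair.
\end{thm}
\begin{proof}
  We may assume that $\lambda\in\Z^g$.  By
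  Proposition~\ref{prop:pointwise}, a point of $Y^\circ$ lies in
  $\Bs(\lambda)$ if and only if all semi-invariants of weight $n\lambda$,
  $n\geq 1$, vanish at its Hasse--Witt matrix.  Now apply
  Propositions~\ref{prop:HM} and~\ref{prop:classes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Say that a test pair $(t,w)$ of degree $1$ \emph{belongs} to a prime
  divisor $D\subset Y$ if $D$ is the closure of $Y_{wt}$.  Since
  $\Bs(\mu)=Y$ when $\mu$ is not dominant, Theorem~\ref{thm:base} has the
  following consequences for any $\mu\in\Q^g$.
  \begin{itemize}
  \item[(i)] We have $\Bs(\mu)\neq Y$ if and only if $\mu\in\Ceff$.
  \item[(ii)] A prime divisor $D$ meeting $Y^\circ$ is not contained in
    $\Bs(\mu)$ if and only if $\mu\in\Ceff$ and $\pair{\mu}{wt}\geq 0$ for
    all pairs belonging to $D$.
  \end{itemize}

  Suppose that $(t,w)$ belongs to $D$.  Then $Z_{wt}$ is an irreducible
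  $B$-stable hypersurface containing the identity matrix.  Its equation is
  thus an irreducible semi-invariant not divisible by $\det$.  By
  Lemma~\ref{lem:transfer}(c), the associated Hasse--Witt form $H_D$ has
  divisor $D$.  Its weight $\eta_D=[Z_{wt}]$ lies in $\Ceff$ by (i), and
  $\partial_wP_t$ is a positive integer multiple of $\eta_D$.  For any
  prime divisor $D$, define $\sigma_D(\lambda)$ by
  formula~\eqref{eq:sigma}, using $\eta_D$ and the rigid pairs belonging
  to $D$; it is $0$ if there are no such pairs.

  We claim that for every prime divisor $D$ and every $\lambda\in\Ceff$,
  \begin{equation}\label{eq:order}
    \min\Big\{\tfrac1n\ord_D(f):n\geq 1,\ 0\neq f\in M_{n\lambda}\Big\}
    \quad\text{exists and equals }\sigma_D(\lambda).
  \end{equation}
  The set in question is nonempty by (i).  We distinguish three cases.

  First suppose that $D$ does not meet $Y^\circ$.  By
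  Proposition~\ref{prop:pointwise} there is a nonzero semi-invariant $F$
  of some weight $n\lambda$.  Write $F=F'\det^c$ with $F'$ not divisible
  by $\det$.  By Fact~\ref{fact}(b) there is a form $s$ of weight
  $(l,\dots,l)$, $l>0$, which does not vanish along $D$.  The form
  $(F'\circ\hw)^l s^{c(p-1)}$ has weight $nl\lambda$, and by
  Lemma~\ref{lem:transfer}(b) it does not vanish along $D$.  So the
  minimum is $0=\sigma_D(\lambda)$.

  If $D$ meets $Y^\circ$ and no pair belongs to $D$, the minimum is $0$ by
  (ii).

  Finally, suppose that some pair belongs to $D$.  Dividing and
  multiplying by powers of $H_D$, we see that the numbers
  $\frac1n\ord_D(f)$ are precisely the rational $a\geq 0$ for which
  $D\not\subset\Bs(\lambda-a\eta_D)$.  By (ii), this condition is a finite
  system of linear inequalities $\ell(\lambda)-a\ell(\eta_D)\geq 0$.  Such
  an inequality bounds $a$ from below only if $\ell(\eta_D)<0$.  This never
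  happens for the inequalities defining $\Ceff$, and for a pair belonging
  to $D$ it happens exactly when the pair is rigid.  The solution set is a
  nonempty interval, so its least element is the greatest of the lower
  bounds, namely $\sigma_D(\lambda)$.  This proves~\eqref{eq:order}.

  If a rigid pair belongs to $D$, then $\sigma_D(n\eta_D)=n$, so
  \eqref{eq:order} gives $M_{n\eta_D}=H_D^nM_0=\F H_D^n$.  Two such
  divisors with proportional weights must therefore coincide.  Hence these
  divisors correspond bijectively to the classes $\RR_j$.  We call them
  $D_j$ and put $H_j=H_{D_j}$; then $\sigma_j=\sigma_{D_j}$, and (d) is
  proved.

  For (b), choose a nonzero $f\in M_{n_0\lambda}$.  For each of the
  finitely many components $D$ of its divisor, choose a form of weight
  $n_D\lambda$ attaining the minimum in~\eqref{eq:order}.  If $n$ is
  divisible by $n_0$ and by all the $n_D$, powers of these forms show that
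  the fixed divisor of $M_{n\lambda}$ is at most
  $n\sum_j\sigma_j(\lambda)D_j$.  By~\eqref{eq:order} it is also at least
  that large.

  By (ii), a weight $\lambda\in\Ceff$ lies in $\Cmin$ exactly when
  $\Bs(\lambda)$ contains no prime divisor meeting $Y^\circ$.
  By~\eqref{eq:order} this means that all $\sigma_j(\lambda)$ vanish, which
  proves (c).

  In (a), the factorization is given by $n_j=\ord_{D_j}(f)$.  We have
  $\lambda\in\Ceff$ by (i), and $n_j\geq\sigma_j(\lambda)$
  by~\eqref{eq:order}.  The same two facts applied to $f_0$ show that its
  weight lies in $\Ceff$ and is killed by every $\sigma_j$.  So this weight
  lies in $\Cmin$.
\end{proof}

\section{Comparison with partial Hasse invariants}\label{sect:comparison}
For $1\leq i\leq g$, the minor formed by the first $i$ rows and the last
$i$ columns is an irreducible semi-invariant of weight
\begin{equation*}
  \theta_i=p(x_1+\dots+x_i)-(x_{g-i+1}+\dots+x_g).
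\end{equation*}
The associated forms $h_i$ are the partial Hasse invariants of~\cite{GK},
where our weight $(k_1,\dots,k_g)$ is written $(-k_g,\dots,-k_1)$.  We now
locate them in our list.

\begin{prop}\label{prop:partial}
  Up to a scalar, $h_i$ is one of the $H_j$ if and only if $2i\leq g$.  In
  that case every nonzero form of weight $(k_1,\dots,k_g)$ vanishes along
  the divisor of $h_i$ to order at least
  \begin{equation*}
    -k_{g-i+1}-\frac{k_1+\dots+k_i+p(k_{i+1}+\dots+k_g)}{p^2-p}.
  \end{equation*}
\end{prop}
\begin{proof}
  Suppose that $2i\leq g$.  Let $u$ have entries $1$ in the first $i$
  places, $p^2$ in place $g-i+1$, and $p$ elsewhere.  Then $\Mat_u$
  consists of the matrices whose upper right $i\times i$ block has first
  column zero.  For a general matrix at which the minor vanishes, this
  column is a combination of the other columns of the block.  It can be
  cleared by a unipotent $b\in B$ acting only on the last $i$ coordinates,
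  and left multiplication by $b^{(p)}$ does not change the first $i$ rows.
  So $Z_u$ is the zero set of the minor.

  Write a nonzero $f\in M_\lambda$ as $h_i^nf'$ with $f'$ not divisible by
  $h_i$.  Theorem~\ref{thm:base} gives $\pair{\lambda-n\theta_i}{u}\geq 0$.
  Since $\pair{\theta_i}{u}=p-p^2$, this is the stated bound on $n$.  In
  particular $h_i$ divides all forms whose weight is a positive multiple
  of $\theta_i$, so its divisor is one of the $D_j$.

  Now suppose that $g/2<i<g$.  Put $i'=g-i$ and
  \begin{equation*}
    \zeta=\theta_{i'}+p(x_{i'+1}+\dots+x_i)
    =p(x_1+\dots+x_i)-(x_{i+1}+\dots+x_g).
  \end{equation*}
  This weight is dominant.  Since $\theta_{i'}\in\Ceff$ and the vectors
  $wt$ have nonnegative entries, we get $\zeta\in\Ceff$.  Choose a nonzero
  form $f$ of some weight $n(p-1)\zeta$.  As
  $p\theta_i=\theta_{i'}+(p-1)\zeta$, the form $h_{i'}^nf$ has weight
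  $np\theta_i$, and it is not a scalar multiple of $h_i^{np}$.  By
  Theorem~\ref{thm:main}(d), $h_i$ is not in the list.  Neither is $h_g$,
  whose divisor does not meet $Y^\circ$.
\end{proof}

For $g=3$ and $i=1$, the proposition says that $h_1$ divides every form
with $k_1+pk_2+p^2k_3<0$.  This is Theorem~3 in the introduction
to~\cite{GK}, where it is proved for $p\geq 5$ and the cases $p=2,3$ are
left open.  Example~\ref{ex:three} shows that this half-space is optimal,
and that two more invariants are needed to reach the minimal cone.

Andreatta and Goren asked whether division by Hasse invariants always
leads to a weight with nonnegative entries.  For Siegel forms and the
invariants $H_j$, this holds for $g=2$ and fails for every larger $g$.

\begin{cor}
  Every weight in $\Cmin$ has $k_1\geq k_2\geq 0$.  On the other hand,
  $(K,K,-1,\dots,-1)$ lies in $\Cmin$ whenever $K\geq gp^{g-1}$.
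\end{cor}
\begin{proof}
  Let $u$ have nonnegative entries.  The equation $a=a^{(p)}\Lang(a)$
  shows that if $\Lang(a)\in\Mat_u$, then the columns of $a$ with $u_j>0$
  span a subspace defined over $\F_p$.  The converse holds when $u$ has
  entries in $\{0,1\}$.

  Take $u=(0,1,0,\dots,0)$.  The matrices $a$ for which the span of the
  last $g-1$ columns contains a given nonzero vector of $\F_p^g$ form a
  hypersurface in $G$.  At a general point of it, we can make that vector
  the second column by multiplying $a$ on the right by an element of $B$.
  So $Z_u$ has codimension at most $1$.  If $k_2<0$, then $\Bs(\lambda)$
  contains a divisor by Theorem~\ref{thm:base}, and $\lambda\notin\Cmin$.

  Now let $u=wt$ for a test pair, and suppose that $u_1=u_2=0$.  For every
  $a$ with $\Lang(a)\in Z_u$, the span of the last $g-2$ columns contains
  a nonzero vector of $\F_p^g$.  This is a closed condition of codimension
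  $2$, so the pair has degree at least $2$.  Test pairs of degree at most
  $1$ therefore have $u_1+u_2\geq 1$.  As all $u_j\leq p^{g-1}$, the weight
  $(K,K,-1,\dots,-1)$ satisfies the inequalities defining $\Cmin$.
\end{proof}

\end{document}
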